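\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{Determining a sound-hard obstacle and its hidden parts from monostatic echoes on two planes or a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A small transducer emits a pulse and records one scalar signal at the same place. We ask whether these echoes determine a sound-hard obstacle in $\R^3$ when the transducer is moved over a surface. We prove two results:

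(i) the echoes along a line segment determine the forward scattering amplitude in the direction of the line;

(ii) the echoes on two arbitrarily small planar patches, or on one patch of a circular cylinder around the obstacle, determine every sound-hard obstacle with $C^2$-boundary, including cavities and components that cannot be seen from the transducer.

No convexity, connectedness, non-trapping or genericity is assumed. The proof combines an analytic continuation of the transducer position around infinity, two low frequency identities, the enclosure method and a rigidity theorem for harmonic vector fields.

\noindent AMS: 35R30, 35L05, 35P25
\end{abstract}

\section{Introduction}

A sonar or an ultrasonic probe listens at the place where it emits. The first arrival of its echo shows the nearest point of an obstacle. The aim of this paper is to prove that the complete echoes, collected on standard measurement surfaces, also determine everything that lies \emph{behind} the visible points.

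We begin with the setting. An \emph{obstacle} is a nonempty bounded open set $D\subset\R^3$ with $C^2$-boundary and connected exterior $\R^3\setminus\overline D$. It may have several components. Its outward unit normal is $\nu$. Fix $\eta>0$ and a radial function $f\in L^2(\R^3)$ with $f\ge0$, $f\neq0$ and support in $\{|x|\le\eta\}$. For a point $p$ with $\dist(p,D)>\eta$, let $u_p$ be the finite energy solution of
\begin{equation}
\left\{
\begin{array}{ll}
\partial_t^2u_p-\Delta u_p=0 & \text{in }(\R^3\setminus\overline D)\times\,]0,\infty[,\\[1mm]
u_p(x,0)=0,\quad \partial_tu_p(x,0)=f(x-p) & \text{in }\R^3\setminus\overline D,\\[1mm]
\partial_\nu u_p=0 & \text{on }\partial D\times\,]0,\infty[.
\end{array}
\right.
\end{equation}
The \emph{echo} at $p$ is the scalar signal
\[
E_D(p,t)=\int f(x-p)\,u_p(x,t)\,dx .
\]

\medskip
\noindent{\bf Problem.} Let $\Gamma$ be a piece of surface outside $D$. Is $D$ determined by $E_D(p,t)$ for $p\in\Gamma$ and $t>0$?
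\medskip

Ikehata \cite{Ihidden} asked for the location and shape of a sound-hard obstacle hidden behind another one, using a wave generated and observed at the same place. Under a-priori conditions he detected the hidden obstacle and bounded its distance from below. His method uses only an indicator function, which is computed from one echo. The Problem asks whether these indicator functions, for $p$ on a surface, contain the shape as well.

Uniqueness is known when a source is combined with receivers on a whole surface; see Isakov \cite{Is}. Much less is known for \emph{monostatic} (back-scattering) data. The enclosure method gives $\dist(p,D)$ \cite{I2010,I2012}. High frequency asymptotics, which go back to Majda \cite{Ma}, give uniqueness for \emph{convex} obstacles; see Li, Liu and Shi \cite{LLS} for far-field data and Li and Liu \cite{LL} for near-field data on a sphere. Kress and Rundell \cite{KR} have a local result near a disc. In planar electrostatics, Hanke, Hyv\"onen and Reusswig \cite{HHR} determined a simply connected insulating cavity by complex analysis. For potentials, Rakesh and Uhlmann \cite{RU} proved uniqueness under an angular control condition.

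If $p$ fills an \emph{open set}, one can continue the data analytically in $p$ up to the unknown boundary, as Liu \cite{Liu} did for an interior problem. This argument fails on a plane or a cylinder, because a nonzero analytic function can vanish there and the echo is not known to solve any equation in $p$. For data on a curve in the plane, \cite{Liu} obtains only spectral comparisons. We know of no published global uniqueness theorem for general non-convex sound-hard obstacles in $\R^3$ from monostatic data on a surface.

We use the indicator function of \cite{I2010,Ihidden} with infinite observation time. For $\tau\in\mathbb C$ put
\[
G_\tau(x,y)=\frac{e^{-\tau|x-y|}}{4\pi|x-y|},\qquad
j_p(x)=\frac{\sinh\tau|x-p|}{\tau|x-p|}.
\]

\begin{definition}
For $\tau>0$ define
\[
I_D(p,\tau)=\int_0^\infty e^{-\tau t}E_D(p,t)\,dt-\iint f(x)G_\tau(x,y)f(y)\,dx\,dy .
\]
\end{definition}

If $\tau>0$ and $(\Delta-\tau^2)g=0$ near $\overline D$, we write $g^s$ for the \emph{scattered field}. This is the decaying solution of the same equation outside $D$ with $\partial_\nu(g+g^s)=0$ on $\partial D$. Our first result turns reflection data into transmission data.

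\begin{theorem}
Let $D_1,D_2$ be obstacles, and let $\ell$ be a line with unit direction $e$ that does not meet $\overline{D_1}\cup\overline{D_2}$. Assume that $E_{D_1}(p,\cdot)=E_{D_2}(p,\cdot)$ for all $p$ in a segment of $\ell$ at distance greater than $\eta$ from both obstacles. Then, for every $\tau>0$, the two obstacles have

(i) the same value $(j_p)^s(p)$ at every $p\in\ell$;

(ii) the same forward scattering amplitude $\lim_{R\to\infty}Re^{\tau R}\,(e^{-\tau e\cdot x})^s(Re)$.
\end{theorem}

The point of (i) is that the incident wave $j_p$ is regular everywhere. At low frequency it is close to a polynomial, so $(j_p)^s(p)$ is expressed through finitely many static fields.

We consider two measurement geometries.

\medskip
\noindent(A) $\Sigma=\Pi_1\cup\Pi_2$ is the union of two distinct planes, which may be parallel. The set $X$ is a connected component of $\R^3\setminus\Sigma$. The aperture is $\Gamma=\Gamma_1\cup\Gamma_2$, where $\Gamma_i$ is a nonempty relatively open subset of $\Pi_i$.

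\smallskip
\noindent(B) $\Sigma$ is an infinite circular cylinder and $X$ is its inside. The aperture $\Gamma$ is a nonempty relatively open subset of $\Sigma$.
\medskip

The following is the main result.

\begin{theorem}
Assume (A) or (B). Let $D_1,D_2$ be obstacles with $\overline{D_j}\subset X$ and $\dist(\Gamma,D_j)>\eta$. If
\[
E_{D_1}(p,t)=E_{D_2}(p,t)\qquad\text{for all }p\in\Gamma,\ t>0,
\]
then $D_1=D_2$.
\end{theorem}

Choosing two faces, we obtain a result for closed measurement surfaces.

\begin{corollary}
The echoes on the boundary of a convex polyhedron determine every obstacle inside it at distance greater than $\eta$ from the boundary.
\end{corollary}

Next consider the configuration of \cite{Ihidden}: an obstacle $D_0$, a possibly empty obstacle $D$ with $\overline D\cap\overline{D_0}=\emptyset$, and a small ball $B$ where the measurements are made. If $B$ lies outside a convex set containing both, we can choose two planes through its centre that miss this set.

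\begin{corollary}
Assume that $D_0\cup D$ lies in a known compact convex set at distance greater than $\eta$ from $B$. There are two flat discs in $B$, depending only on this set, such that the indicator functions $I_{D_0\cup D}(p,\cdot)$ with $p$ in the discs determine $D_0\cup D$.
\end{corollary}

Thus the existence, the location and the whole shape of $D$ are determined. It does not matter how deep in the shadow $D$ lies, and $D_0$ need not be known.

\begin{remark}
Some condition like $\overline{D_j}\subset X$ is necessary. Take two perpendicular planes and two equal balls exchanged by the half-turn about the line $\Pi_1\cap\Pi_2$, in opposite quadrants. The reflections in $\Pi_1$ and $\Pi_2$ send this obstacle to one and the same different obstacle, which has the same echoes on both planes.
\end{remark}

\begin{remark}
Unlike \cite{Ihidden}, we use many transducer positions and all $t>0$, and we give no stability estimate or reconstruction formula. The cases of a single plane, of a sphere and of far-field back-scattering data are not settled here.
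\end{remark}

The paper is organized as follows. Theorem 1.1 is proved in Section 2. Expansions at infinity along a ray were used for holographic uniqueness by Novikov \cite{No}. Here we use both ends of a line, together with Liouville's theorem. Theorem 1.2 is proved in Section 3. Its key point is Proposition 3.1, which gives two linear identities between the static fields of $D_1$ and $D_2$. The enclosure method then supplies a common piece of the two boundaries. On this piece the identities form an overdetermined system, which is shown in Section 4 to have only the trivial solution. The Appendix contains the proofs of two lemmas.

\section{Proof of Theorem 1.1}

We recall some facts on layer potentials for $C^2$-surfaces \cite[Chapter 2]{CK}. For $\varphi\in C(\partial D)$ put
\[
\mathcal S_\tau\varphi(x)=\int_{\partial D}G_\tau(x,y)\varphi(y)\,dS,\qquad
A_\tau\varphi(x)=\frac{\varphi(x)}2-\int_{\partial D}\partial_{\nu(x)}G_\tau(x,y)\varphi(y)\,dS .
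\]
The exterior normal derivative of $\mathcal S_\tau\varphi$ is $-A_\tau\varphi$, and the interior one is $\varphi-A_\tau\varphi$. The operator $A_\tau$ on $C(\partial D)$ is entire in $\tau$ and Fredholm of index zero. If $A_\tau\varphi$ is H\"older continuous, then $\mathcal S_\tau\varphi$ is $C^1$ up to $\partial D$ from both sides.

For $\tau\ge0$ the operator $A_\tau$ is invertible. Indeed, if $A_\tau\varphi=0$, then $\mathcal S_\tau\varphi$ vanishes outside $D$, hence also inside, and so $\varphi=0$. In particular $A_\tau^{-1}$ is holomorphic near $\tau=0$. For functions $g,h$ of class $C^1$ near $\overline D$ define
\begin{equation}
h^s=\mathcal S_\tau A_\tau^{-1}\partial_\nu h,\qquad
T_\tau(g,h)=\int_{\partial D}g\,A_\tau^{-1}\partial_\nu h\,dS .
\end{equation}
This agrees with the earlier meaning of $h^s$, and $h^s(x)=T_\tau(G_\tau(\cdot,x),h)$.

\begin{lemma}
Let $\tau\ge0$, and let $g,h$ solve $(\Delta-\tau^2)g=(\Delta-\tau^2)h=0$ near $\overline D$. Then
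\begin{equation}
T_\tau(g,h)=\int_D(\nabla g\cdot\nabla h+\tau^2gh)\,dx
+\int_{\R^3\setminus\overline D}(\nabla g^s\cdot\nabla h^s+\tau^2g^sh^s)\,dx .
\end{equation}
In particular $T_\tau$ is symmetric on such functions.
\end{lemma}

\begin{proof}
The density $A_\tau^{-1}\partial_\nu h$ is the interior normal derivative of $h^s$ plus $\partial_\nu h$. Green's formula in $D$ therefore gives
\[
T_\tau(g,h)=\int_{\partial D}h^s\,\partial_\nu g\,dS+\int_{\partial D}g\,\partial_\nu h\,dS .
\]
The second integral is the first term of (2.2). Since $\partial_\nu g=-\partial_\nu g^s$ from outside, the first integral is the second term.
\end{proof}

Define
\[
\rho_D(p,\tau)=T_\tau\bigl(G_\tau(\cdot,p),G_\tau(\cdot,p)\bigr),\qquad p\notin\overline D .
\]
This function is real-analytic in $p$. If $(\Delta-\tau^2)h=0$ near the support of $f(\cdot-p)$, the mean value theorem gives $\int f(x-p)h(x)\,dx=c(\tau)h(p)$, where $c(\tau)=\int fj_0\,dx>0$. Hence the free field $v=\int G_\tau(\cdot,y)f(y-p)\,dy$ equals $c(\tau)G_\tau(\cdot,p)$ near $\overline D$. The Laplace transform of $u_p$ is $v+v^s$. A second use of the mean value theorem gives
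\begin{equation}
I_D(p,\tau)=c(\tau)^2\rho_D(p,\tau).
\end{equation}

\begin{proposition}
Fix $\tau>0$, and let $T$ be the difference of the forms $T_\tau$ of two obstacles $D_1$ and $D_2$. Let $\ell$ be a line that does not meet $\overline{D_1}\cup\overline{D_2}$. If $\rho_{D_1}(\cdot,\tau)=\rho_{D_2}(\cdot,\tau)$ on a segment of $\ell$, then for every $p\in\ell$
\[
T(g,h)=0\qquad\text{for all }g,h\in\operatorname{span}\{G_\tau(\cdot,p),\,G_{-\tau}(\cdot,p)\}.
\]
\end{proposition}

\begin{proof}
Write $p=a+se$ with $|e|=1$. By analyticity, $T(G_\tau(\cdot,p),G_\tau(\cdot,p))=0$ for all real $s$. Let $U$ be a ball containing the closures of both obstacles. For $s_0$ large, $s\in\mathbb C$ with $|s|>s_0$ and $x\in\overline U$, put
\[
r(s,x)=s\Bigl(1-\frac{2e\cdot(x-a)}s+\frac{|x-a|^2}{s^2}\Bigr)^{1/2},\qquad
g_\pm(s)=\frac{e^{\mp\tau r}}{4\pi r},
\]
with the principal square root. The functions $g_\pm$ are single-valued and holomorphic in $|s|>s_0$, with values in $C^1(\overline U)$. We have $r=|x-p|$ for $s>s_0$ and $r=-|x-p|$ for $s<-s_0$. Thus
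\[
g_\pm(s)=G_{\pm\tau}(\cdot,p)\quad(s>s_0),\qquad g_\pm(s)=-G_{\mp\tau}(\cdot,p)\quad(s<-s_0).
\]
The holomorphic function $T(g_+,g_+)$ vanishes for $s>s_0$, hence also for $s<-s_0$. This says that $T(G_{-\tau}(\cdot,p),G_{-\tau}(\cdot,p))=0$ for $s<-s_0$. By real-analyticity the same holds on all of $\ell$.

It remains to treat the mixed term. Since $j_p=2\pi\tau^{-1}(G_{-\tau}(\cdot,p)-G_\tau(\cdot,p))$, the two identities just proved and the symmetry of $T$ give
\begin{equation}
T(j_p,j_p)=-8\pi^2\tau^{-2}\,T\bigl(G_\tau(\cdot,p),G_{-\tau}(\cdot,p)\bigr),\qquad p\in\ell .
\end{equation}
The left-hand side extends to an entire function of $s$, because $j_p$ is a power series in $r^2$. For $|s|>s_0$ this function equals $-8\pi^2\tau^{-2}T(g_+,g_-)$. As $|s|\to\infty$ we have $r=s-e\cdot(x-a)+O(|s|^{-1})$ in $C^1(\overline U)$. The factors $e^{\mp\tau s}$ cancel, and so
\begin{equation}
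16\pi^2s^2\,T(g_+,g_-)\longrightarrow T(e^{\tau e\cdot x},e^{-\tau e\cdot x}).
\end{equation}
The entire function therefore tends to zero at infinity. By Liouville's theorem both sides of (2.4) vanish.
\end{proof}

Under the assumptions of Theorem 1.1, formula (2.3) shows that Proposition 2.1 applies for every $\tau>0$. Since $(j_p)^s(p)=T_\tau(G_\tau(\cdot,p),j_p)$, we get (i). The limit in (ii) equals $(4\pi)^{-1}T_\tau(e^{\tau e\cdot x},e^{-\tau e\cdot x})$, so (ii) follows from (2.5). \qed

\section{Proof of Theorem 1.2}

Let $\mathcal K$ be the convex hull of $\overline{D_1}\cup\overline{D_2}$. Since $X$ is convex, $\mathcal K$ is a compact subset of $X$. Let $\Omega$ be the unbounded component of $\R^3\setminus(\overline{D_1}\cup\overline{D_2})$. By (2.3) and analyticity,
\begin{equation}
\rho_{D_1}(p,\tau)=\rho_{D_2}(p,\tau)\qquad\text{for all }p\in\Sigma,\ \tau>0 .
\end{equation}
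Every point of $\Sigma$ lies on a line contained in $\Sigma$. So the conclusion of Proposition 2.1 holds for all $p\in\Sigma$ and $\tau>0$.

\subsection{Two identities for the static fields}

For an obstacle $D$, use (2.1) with $\tau=0$ to define
\[
\Phi=(x_1^s,x_2^s,x_3^s),\qquad \psi=(|x|^2/2)^s,
\]
\[
V=|D|,\qquad M=\bigl(T_0(x_j,x_k)\bigr)_{j,k},\qquad b=\bigl(T_0(x_j,|x|^2/2)\bigr)_j .
\]
These are classical objects of low frequency scattering \cite{DK}. By Lemma 2.1, $M$ is symmetric and positive definite. The flux of $\mathcal S_0\varphi$ through a large sphere shows that $\int_{\partial D}\varphi\,dS=\int_{\partial D}A_0\varphi\,dS$. Hence
\begin{equation}
\Phi=\frac{Mx}{4\pi|x|^3}+O(|x|^{-3}),\qquad
\psi=\frac{3V}{4\pi|x|}+\frac{b\cdot x}{4\pi|x|^3}+O(|x|^{-3}),
\end{equation}
and these expansions continue in homogeneous terms. Put $C_p=\frac12(G_\tau(\cdot,p)+G_{-\tau}(\cdot,p))$ and
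\[
P=\psi-x\cdot\Phi,\qquad Q=3V\psi+(Mx-b)\cdot\Phi .
\]

\begin{lemma}
Let $p\notin\overline D$. In the Taylor series at $\tau=0$, the coefficient of $\tau^2$ in $T_\tau(j_p,j_p)$ is $V$. The coefficients of $\tau^2$ and $\tau^5$ in $T_\tau(C_p,j_p)$ are $P(p)/3$ and $-Q(p)/(36\pi)$.
\end{lemma}

\begin{proof}
Both $C_p$ and $j_p$ are even in $\tau$, and
\[
C_p=G_0(\cdot,p)+O(\tau^2),\qquad j_p=1+O(\tau^2),\qquad \partial_\nu j_p=\tfrac13\tau^2(x-p)\cdot\nu+O(\tau^4).
\]
Put $\varphi=A_0^{-1}((x-p)\cdot\nu)$. Then
\[
\int_{\partial D}\varphi\,dS=3V,\qquad \int_{\partial D}y\,\varphi(y)\,dS=b-Mp,\qquad \mathcal S_0\varphi(p)=P(p).
\]
This gives the two coefficients of $\tau^2$.

The coefficient of $\tau$ in $G_\tau$ is constant, and that of $\tau^3$ is $-|x-y|^2/(24\pi)$. Hence $A_\tau=A_0+\tau^2A_2+\tau^3A_3+\cdots$, where
\[
A_3\varphi(x)=\frac1{12\pi}\,\nu(x)\cdot\int_{\partial D}(x-y)\varphi(y)\,dS=\frac1{12\pi}(3Vx+Mp-b)\cdot\nu(x).
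\]
The first odd term of $A_\tau^{-1}$ is $-\tau^3A_0^{-1}A_3A_0^{-1}$. So the coefficient of $\tau^5$ is
$-\frac13\mathcal S_0A_0^{-1}A_3\varphi(p)=-Q(p)/(36\pi)$.
\end{proof}

In this subsection, subscripts $1$ and $2$ on these objects refer to $D_1$ and $D_2$. Proposition 2.1 and Lemma 3.1 give $V_1=V_2=:V$, and $P_1=P_2$, $Q_1=Q_2$ on $\Sigma$. The functions $P$ and $Q$ are biharmonic, and this allows us to leave $\Sigma$.

\begin{lemma}
Assume (A) or (B). Let $F=h_0+x\cdot h$, where $h_0$ and the components of $h$ are Newtonian potentials of finite real measures supported in $\mathcal K$, and $h=O(|x|^{-2})$. If $F=0$ on $\Sigma$, then $F=0$ in $\R^3\setminus\mathcal K$.
\end{lemma}

The proof is given in the Appendix. For a polynomial $q$, let $\delta[q]$ denote the difference in $\Omega$ of the static fields $q^s$ of $D_1$ and $D_2$. It is harmonic and tends to zero at infinity.

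\begin{proposition}
There are Cartesian coordinates and numbers $m_1,m_2,m_3>0$ such that $W=(\delta[x_1],\delta[x_2],\delta[x_3])$ satisfies
\begin{equation}
x\cdot W=\delta[|x|^2/2],\qquad \sum_{i=1}^3m_ix_iW_i=0\qquad\text{in }\Omega .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma 3.2 and analytic continuation, $P_1=P_2$ and $Q_1=Q_2$ in $\Omega$. The terms of order $|x|^{-1}$ in $P_1=P_2$ give $M_1=M_2=:M$.

Next let $e$ be a unit vector with $Me=me$, and write
\[
e\cdot(\Phi_1-\Phi_2)(te)=\frac{\beta}{4\pi t^3}+O(t^{-4})\qquad(t\to\infty).
\]
By (3.2), the terms of order $t^{-2}$ in the two identities at $x=te$ are
\[
(b_1-b_2)\cdot e-\beta=0,\qquad (3V-m)(b_1-b_2)\cdot e+m\beta=0 .
\]
Thus $3V(b_1-b_2)\cdot e=0$ for every eigenvector $e$, and so $b_1=b_2=:b$.

The identities now read $\psi_1-\psi_2=x\cdot(\Phi_1-\Phi_2)$ and $(Nx-b)\cdot(\Phi_1-\Phi_2)=0$, where $N=M+3V\,\mathrm{Id}$ is positive definite. With $x_0=N^{-1}b$ they become
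\[
\delta[|x-x_0|^2/2]=(x-x_0)\cdot(\Phi_1-\Phi_2),\qquad N(x-x_0)\cdot(\Phi_1-\Phi_2)=0 .
\]
Take $x_0$ as the origin and eigenvectors of $N$ as the axes.
\end{proof}

We keep these coordinates. Applying $\Delta$ to (3.3), we obtain
\begin{equation}
\sum_i\partial_iW_i=0,\qquad \sum_im_i\,\partial_iW_i=0\qquad\text{in }\Omega .
\end{equation}

\subsection{The case of a repeated eigenvalue}

The next lemma is a static version of Schiffer's argument \cite[Section 5.1]{CK2}. Its proof is also in the Appendix.

\begin{lemma}
If $\delta[q]=0$ in $\Omega$ for some nonzero polynomial $q=a_0|x|^2/2+a\cdot x$ with real coefficients, then $D_1=D_2$.
\end{lemma}

If $m_1=m_2=m_3$, then (3.3) gives $\delta[|x|^2/2]=0$. If exactly two of the $m_i$ coincide, say $m_1=m_2\ne m_3$, then (3.4) gives $\partial_3W_3=0$. In that case $W_3$ vanishes on each line parallel to the third axis that misses $\mathcal K$, and hence in $\Omega$. In both cases Lemma 3.3 shows that $D_1=D_2$.

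\subsection{The case of distinct eigenvalues}

Here we need the high frequency information provided by the enclosure method.

\begin{lemma}
The surfaces $\partial D_1$ and $\partial D_2$ share a nonempty open piece $\Lambda$ with positive Gauss curvature. On $\Lambda$ their outward normals agree, and the outer side of $\Lambda$ lies in $\Omega$.
\end{lemma}

\begin{proof}
We first recall Ikehata's formula \cite{I2010,I2012} in the form
\begin{equation}
\lim_{\tau\to\infty}\frac1{2\tau}\log\rho_D(p,\tau)=-d,\qquad d=\dist(p,D).
\end{equation}
To check it, use (2.2) with $g=h=G_\tau(\cdot,p)$ and $\tau\ge1$. The first term lies between $c_\epsilon e^{-2\tau(d+\epsilon)}$ and $C\tau^2e^{-2\tau d}$ for every $\epsilon>0$. The second term $\mathcal E$ equals $\int_{\partial D}g^s\partial_\nu g\,dS$. The trace theorem gives $\mathcal E\le C\tau e^{-\tau d}\mathcal E^{1/2}$, which proves (3.5). By (3.1), the functions $\dist(\cdot,D_1)$ and $\dist(\cdot,D_2)$ agree on $\Sigma$.

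In case (A), let $\Sigma_0=\Pi_1$ and let $n$ be its unit normal pointing away from $X$. In case (B), let $\Sigma_0=\Sigma$ and let $n$ be a unit vector orthogonal to the axis. Let $y_0$ be a point of $\overline{D_1}$ farthest from $-Ln$, with $L$ large. Then $\nu(y_0)$ is close to $n$, and $\overline{D_1}$ lies in a ball that touches it at $y_0$. So $y_0$ has a neighbourhood $\Lambda$ in $\partial D_1$ with positive Gauss curvature such that, for each $y\in\Lambda$, the tangent plane at $y$ supports $D_1$ and the normal ray meets $\Sigma_0$ at a point $p=y+t\nu(y)$, $t>0$.

We have $t=\dist(p,D_1)=\dist(p,D_2)$. Choose $y'\in\overline{D_2}$ with $|p-y'|=t$. For $x\in\Sigma_0$,
\[
(x-y)\cdot\nu(y)\le\dist(x,D_1)=\dist(x,D_2)\le|x-y'|,
\]
with equality at $x=p$. Hence the unit vectors $\nu(y)$ and $(p-y')/t$ have the same projection on the tangent plane of $\Sigma_0$ at $p$. Both point away from the side of this plane that contains $\mathcal K$. So they are equal, and $y=y'\in\partial D_2$.

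Thus $\Lambda\subset\partial D_2$, and $\Lambda$ is open in $\partial D_2$ because both are $C^2$-surfaces. The open ball with centre $p$ and radius $t$ misses both obstacles, lies in $\Omega$ and touches $\Lambda$ at $y$. This gives the last two assertions.
\end{proof}

On $\Lambda$ the fields $q^s$ of the two obstacles have the same normal derivative. So $W$ is $C^1$ up to $\Lambda$ and, by (3.3),
\begin{equation}
\partial_\nu W=0,\qquad \sum_i\nu_iW_i=0,\qquad \sum_im_i\nu_iW_i=0\qquad\text{on }\Lambda .
\end{equation}

\begin{proposition}
Let $m_1,m_2,m_3$ be distinct and positive. Let $W$ be a harmonic vector field in $\Omega$ that is $C^1$ up to $\Lambda$ and tends to zero at infinity. If $W$ satisfies $\sum_im_ix_iW_i=0$, (3.4) and (3.6), then $W=0$.
\end{proposition}

Proposition 3.2 gives $\delta[x_1]=0$, and Lemma 3.3 completes the proof of Theorem 1.2. \qed

\section{Proof of Proposition 3.2}

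Assume that $W\neq0$. We shall show that $\Lambda$ belongs to one of two explicit families of surfaces, and then exclude both. We shrink $\Lambda$ whenever necessary. We also use the fact that a harmonic function, $C^1$ up to $\Lambda$, vanishes if its Cauchy data vanish on an open piece of $\Lambda$. Indeed, its extension by zero is harmonic.

\subsection{The surface is separable}

Put
\[
\mu=(m_2-m_3,\;m_3-m_1,\;m_1-m_2),\qquad \lambda_i=m_i\mu_i,\qquad z_i=W_i/\mu_i .
\]
All $\mu_i$ and $\lambda_i$ are nonzero, and $\sum\mu_i=\sum\lambda_i=0$. The vectors $\mu$ and $\lambda$ are independent, so a vector orthogonal to both is a multiple of $(1,1,1)$. Hence (3.4) and (3.6) give
\begin{equation}
\partial_1z_1=\partial_2z_2=\partial_3z_3\quad\text{in }\Omega,\qquad
\nu_1z_1=\nu_2z_2=\nu_3z_3\quad\text{on }\Lambda .
\end{equation}

The Gauss map of $\Lambda$ is a local diffeomorphism, so we may assume that $x_1x_2x_3\,\nu_1\nu_2\nu_3\ne0$ on $\Lambda$. Any two of the $x_i$ are then coordinates on $\Lambda$. By (4.1) there is $\kappa\in C^1(\Lambda)$ with
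\[
z_1=\kappa\nu_2\nu_3,\qquad z_2=\kappa\nu_3\nu_1,\qquad z_3=\kappa\nu_1\nu_2 .
\]
Since $W\ne0$ and $\partial_\nu W=0$, the function $\kappa$ does not vanish identically. Changing the sign of $W$ if necessary, we may assume that $\kappa>0$. Put $n_i=\kappa\nu_i$.

The field $U=(z_1,-z_2,0)$ is harmonic and divergence-free. On $\Lambda$ it satisfies
\[
\partial_\nu U=0,\qquad U=n_3\,\nu\times e_3 .
\]
So its surface divergence, which is $\dv U-\nu\cdot\partial_\nu U$, vanishes. The surface divergence of $\nu\times e_3$ also vanishes, because the shape operator $S=d\nu$ is symmetric. Hence $n_3$ is constant along $\nu\times e_3$, that is, along the level curves of $x_3$. The same argument applies to the other indices:
\[
n_i=n_i(x_i),\qquad i=1,2,3 .
\]

Put $y_i(x_i)=x_i/n_i(x_i)\ne0$. Since $z_i=\kappa^2\nu_1\nu_2\nu_3/n_i$, the relation $\sum m_ix_iW_i=0$ becomes
\begin{equation}
\lambda_1y_1+\lambda_2y_2+\lambda_3y_3=0\qquad\text{on }\Lambda .
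\end{equation}
The gradient of the left-hand side is normal to $\Lambda$. Thus $\lambda_iy_i'=\gamma n_i$ with a common factor $\gamma$. This factor is a function of $x_1$ alone and also of $x_2$ alone, so it is constant. Integrating $\lambda_iy_iy_i'=\gamma x_i$, we obtain constants $\epsilon_i$ with
\begin{equation}
\lambda_iy_i^2=\gamma x_i^2+\epsilon_i,\qquad n_i'=\frac{\epsilon_i}{\lambda_iy_i^3}.
\end{equation}
In particular the $n_i$ are real-analytic. The surface $\Lambda$ is a piece of a regular level set of $\sum_i\int n_i\,dx_i$, so it is real-analytic. By elliptic regularity for the Neumann problem, $W$ is smooth up to $\Lambda$.

\subsection{A compatibility condition}

Let $H=\operatorname{tr}S$. Since $\nu_i=n_i/\kappa$ and $\kappa^2=\sum n_j^2$,
\begin{equation}
H=\frac1\kappa\sum_jn_j'-\frac1{\kappa^3}\sum_jn_j^2n_j' .
\end{equation}

\begin{lemma}
For each $i$, the function $H+n_i'/\kappa$ on $\Lambda$ depends only on $x_i$.
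\end{lemma}

\begin{proof}
It suffices to take $i=3$. We have $\curl\curl U=\nabla\dv U-\Delta U=0$. So the one-form $\curl U\cdot dx$ is closed, and so is its restriction to $\Lambda$.

Let $t_1,t_2$ be an orthonormal tangent frame. Since $\partial_\nu U=0$, we have $\curl U=\sum_at_a\times\partial_{t_a}U$ on $\Lambda$. Since $U$ is tangent, $\nu\cdot\partial_{t_a}U=-U\cdot St_a$. Therefore the tangential part of $\curl U$ is $\nu\times SU$. For a tangent vector $v$ we have $\nu\times S(\nu\times v)=-(Hv-Sv)$. Hence the restricted form is
\[
-n_3\,(H\,dx_3-d\nu_3).
\]
As $n_3$ depends only on $x_3$, closedness means that $d(n_3H+n_3'\nu_3)\wedge dx_3=0$. So $n_3H+n_3'\nu_3$ depends only on $x_3$. Division by $n_3=\kappa\nu_3$ gives the assertion.
\end{proof}

\subsection{The case $\gamma=0$}

Here the $y_i$ are constant. So $n_i=a_ix_i$ with $a_i=1/y_i$, and $\sum a_ix_i^2$ is constant on $\Lambda$. In the coordinates $(x_1,x_2)$,
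\[
\kappa^2=\mathrm{const}+a_1(a_1-a_3)x_1^2+a_2(a_2-a_3)x_2^2 .
\]
By Lemma 4.1, $(a_1-a_2)/\kappa$ is a function of $x_1$ plus a function of $x_2$. Taking the mixed derivative, we get
\[
a_1a_2(a_1-a_2)(a_1-a_3)(a_2-a_3)\,x_1x_2\,\kappa^{-5}=0 .
\]
Thus two of the $y_i$ are equal. By (4.2) and $\sum\lambda_i=0$, all three are equal. So $\Lambda$ lies on a sphere $|x|=R$, and $\kappa$ is constant. The harmonic function
\[
\frac{\kappa}{5R^2}\,x_2x_3\Bigl(3+\frac{2R^5}{|x|^5}\Bigr)
\]
has the same Cauchy data on $\Lambda$ as $z_1$. It therefore equals $z_1$ in the connected set $\Omega\setminus\{0\}$. This contradicts the decay of $W$.

\subsection{The case $\gamma\ne0$}

Now $y_i'\neq0$, so $(y_1,y_2)$ are coordinates on $\Lambda$. By (4.2), $y_3$ is a linear function of them. From (4.3),
\[
n_j^2=\frac1\gamma\Bigl(\lambda_j-\frac{\epsilon_j}{y_j^2}\Bigr),\qquad
\kappa^2=-\frac1\gamma\sum_j\frac{\epsilon_j}{y_j^2}.
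\]
Thus, in these coordinates, $\kappa$ is homogeneous of degree $-1$ and each $n_j'$ is homogeneous of degree $-3$. Substituting into (4.4), we find
\[
H+\frac{n_1'}\kappa=R_{-2}+R_0,\qquad R_0=-\frac1{\gamma\kappa^3}\sum_j\frac{\epsilon_j}{y_j^3},
\]
where $R_k$ is homogeneous of degree $k$. By Lemma 4.1 the left-hand side depends only on $y_1$. Apply the operator $y_1\partial_{y_1}+y_2\partial_{y_2}+2$, which annihilates $R_{-2}$. It follows that $R_0$ depends only on $y_1$. Being homogeneous of degree $0$, it is constant. So there is a constant $C$ such that
\begin{equation}
\Bigl(\sum_j\frac{\epsilon_j}{y_j^3}\Bigr)^2=C\Bigl(\sum_j\frac{\epsilon_j}{y_j^2}\Bigr)^3 .
\end{equation}
This is an identity of rational functions on the plane $\sum\lambda_jy_j=0$.

Since $\kappa\neq0$, some $\epsilon_j$ is nonzero, say $\epsilon_1$. Expand (4.5) in powers of $y_1$ with $y_2\ne0$ fixed. The coefficient of $y_1^{-6}$ gives $C\epsilon_1=1$. The left-hand side has no term in $y_1^{-4}$. Hence $\epsilon_2y_2^{-2}+\epsilon_3y_3^{-2}=0$ on the line $y_1=0$, that is,
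\[
\epsilon_2\lambda_2^2+\epsilon_3\lambda_3^2=0 .
\]
The argument for the leading coefficient applies to every index, so each nonzero $\epsilon_j$ equals $1/C$. In particular $\epsilon_2$ and $\epsilon_3$ cannot have opposite signs, and therefore $\epsilon_2=\epsilon_3=0$. By (4.3), $n_2$ and $n_3$ are constant, and so is $\nu_2/\nu_3$. This is impossible, because the Gauss map is a local diffeomorphism.

Both cases are excluded, and Proposition 3.2 is proved. \qed

\section{Appendix}

\subsection{Proof of Lemma 3.2}

Note that $F$ and $\nabla F$ tend to zero at infinity, and that $\Delta F=2\dv h$ is harmonic and $O(|x|^{-3})$. The set $\R^3\setminus\mathcal K$ is connected.

\medskip
\noindent\emph{Case (A).} Choose coordinates with $\Pi_1=\{x_3=0\}$ and $\mathcal K\subset\{x_3>0\}$. Write $x=(x',x_3)$. For $x_3\le0$ put
\[
g(x)=\frac12\int_{-\infty}^{x_3}\Delta F(x',t)\,dt .
\]
Then $g$ is harmonic, $g=O(|x|^{-2})$ and $\Delta(x_3g)=\Delta F$. So $F-x_3g$ is harmonic in the lower half-space, vanishes on $\Pi_1$ and tends to zero at infinity. Hence $F=x_3g$ there.

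The quotient $F/x_3$ is real-analytic in $\R^3\setminus\mathcal K$, since $F=0$ on $\Pi_1$. It is harmonic in the lower half-space, and hence in all of $\R^3\setminus\mathcal K$. It tends to zero at infinity, because $F$ and $\partial_3F$ do. It vanishes on $\Pi_2\setminus\Pi_1$, and so on $\Pi_2$. By the maximum principle it vanishes in the half-space bounded by $\Pi_2$ that does not contain $\mathcal K$. Analytic continuation gives $F=0$.

\medskip
\noindent\emph{Case (B).} Use cylindrical coordinates $(r,\theta,x_3)$ with $\Sigma=\{r=R\}$. We have $|x|^{-1}=\frac12\Delta|x|$ and $(x_j-y_j)/|x-y|=\partial_{x_j}|x-y|$. Hence $F=|\cdot|*\sigma$ outside $\mathcal K$, where $\sigma$ is a distribution supported in $\mathcal K\subset\{r<R\}$.

Let $I_l$ and $K_l$ be the modified Bessel functions. For $r>0$, the Fourier transform of $|x|$ in $x_3$ equals $2k^{-1}\partial_kK_0(kr)$ on $k>0$. For $r>r_y$, Graf's formula reads
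\[
K_0(k|x'-y'|)=\sum_{l\in\mathbb Z}K_l(kr)I_l(kr_y)e^{il(\theta-\theta_y)} .
\]
So for $r\ge R$ and $k>0$, the $l$-th angular coefficient of the Fourier transform of $F$ is
\[
\frac2k\bigl(\alpha_l(k)\,rK_l'(kr)+\beta_l(k)K_l(kr)\bigr),
\]
where
\[
\alpha_l(k)=\bigl\langle\sigma,\,e^{-iky_3-il\theta_y}I_l(kr_y)\bigr\rangle,\qquad
\beta_l(k)=\bigl\langle\sigma,\,e^{-iky_3-il\theta_y}r_yI_l'(kr_y)\bigr\rangle
\]
are entire in $k$. The assumption gives $\alpha_lRK_l'(kR)+\beta_lK_l(kR)=0$. Continuing once around $k=0$ adds a nonzero multiple of $I_l$ to $K_l$. Hence also $\alpha_lRI_l'(kR)+\beta_lI_l(kR)=0$. The Wronskian of $I_l$ and $K_l$ does not vanish, so $\alpha_l=\beta_l=0$.

Since $F$ is real, its Fourier transform is supported at $k=0$ when $r\ge R$. Thus $F$ is a polynomial in $x_3$ there. It tends to zero at infinity, so it vanishes for $r\ge R$, and therefore outside $\mathcal K$. \qed

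\subsection{Proof of Lemma 3.3}

Put $\Omega_j=\R^3\setminus\overline{D_j}$. Let $u_j=q+q^s$ be the total static field of $D_j$, so that $u_1=u_2$ in $\Omega$. Suppose that $D_1\neq D_2$. We may assume that $\Omega\neq\Omega_1$. Since $\Omega_1$ is connected, the set $Z=\partial\Omega\cap\Omega_1$ is nonempty.

Every point of $Z$ lies on $\partial D_2$. Near such a point, $\Omega$ is the outer side of $\partial D_2$ and the inner side belongs to $Y=\Omega_1\setminus\overline\Omega$. Thus $Y$ is a nonempty bounded open set whose boundary in $\Omega_1$ is the $C^2$-surface $Z$. By continuity of the gradients, $\partial_\nu u_1=\partial_\nu u_2=0$ on $Z$.

For small $\epsilon>0$, let $\zeta_\epsilon$ be a smooth function of $\dist(x,D_1)$ that equals $0$ at distances below $\epsilon$ and $1$ at distances above $2\epsilon$, with $|\nabla\zeta_\epsilon|\le C/\epsilon$. Since $u_1$ is $C^1$ up to $\partial D_1$ and $\partial_\nu u_1=0$ there, we have $\nabla u_1\cdot\nabla\zeta_\epsilon=o(1/\epsilon)$ uniformly, on a layer of volume $O(\epsilon)$. Apply the divergence theorem in $Y$ to $\zeta_\epsilon\nabla u_1$ and to $\zeta_\epsilon u_1\nabla u_1$, and let $\epsilon\to0$. As $\Delta u_1=3a_0$, we obtain
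\[
3a_0|Y|=0,\qquad \int_Y\bigl(|\nabla u_1|^2+3a_0u_1\bigr)\,dx=0 .
\]
So $a_0=0$ and $\nabla u_1=0$ in $Y$. By analyticity, $u_1$ is constant in $\Omega_1$. But $u_1-q$ tends to zero at infinity and $q$ is not constant. This is a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{CK} Colton, D. and Kress, R., Integral equation methods in scattering theory, Wiley, New York, 1983.

\bibitem{CK2} Colton, D. and Kress, R., Inverse acoustic and electromagnetic scattering theory, fourth ed., Springer, 2019.

\bibitem{DK} Dassios, G. and Kleinman, R., Low frequency scattering, Oxford University Press, 2000.

\bibitem{HHR} Hanke, M., Hyv\"onen, N. and Reusswig, S., An inverse backscatter problem for electric impedance tomography, SIAM J. Math. Anal., {\bf 41}(2009), 1948--1966.

\bibitem{I2010} Ikehata, M., The enclosure method for inverse obstacle scattering problems with dynamical data over a finite time interval, Inverse Problems, {\bf 26}(2010), 055010.

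\bibitem{I2012} Ikehata, M., The enclosure method for inverse obstacle scattering problems with dynamical data over a finite time interval II. Obstacles with a dissipative boundary or finite refractive index and back-scattering data, Inverse Problems, {\bf 28}(2012), 045010.

\bibitem{Ihidden} Ikehata, M., Detecting a hidden obstacle via the time domain enclosure method. A scalar wave case, arXiv preprint, September 2017.

\bibitem{Is} Isakov, V., On uniqueness of obstacles and boundary conditions from restricted dynamical and scattering data, Inverse Problems and Imaging, {\bf 2}(2008), 151--165.

\bibitem{KR} Kress, R. and Rundell, W., Inverse obstacle scattering using reduced data, SIAM J. Appl. Math., {\bf 59}(1998), 442--454.

\bibitem{LL} Li, J. and Liu, X., Inverse obstacle scattering from multi-frequency near-field backscattering data, arXiv:2604.09642.

\bibitem{LLS} Li, J., Liu, X. and Shi, Q., Identifying convex obstacles from backscattering far field data, arXiv:2505.11850.

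\bibitem{Liu} Liu, X., The interior inverse scattering problem from backscattering data: spectral comparison and uniqueness results, arXiv:2610.08011.

\bibitem{Ma} Majda, A., High frequency asymptotics for the scattering matrix and the inverse problem of acoustical scattering, Comm. Pure Appl. Math., {\bf 29}(1976), 261--291.

\bibitem{No} Novikov, R. G., A holographic uniqueness theorem, arXiv:2310.11127.

\bibitem{RU} Rakesh and Uhlmann, G., The point source inverse back-scattering problem, arXiv:1403.1766.

\end{thebibliography}

\end{document}
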